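\documentclass[leqno,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\hol}{\mathrm{hol}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\inp}[2]{\langle#1,#2\rangle}
\renewcommand{\leq}{\leqslant}
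\renewcommand{\geq}{\geqslant}

\title{Constant mean curvature surfaces of genus zero with finite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
This article proves that the round sphere and the round cylinder are the only properly embedded, or Alexandrov embedded, surfaces of genus zero in $\R^3$ with nonzero constant mean curvature and finite total curvature. This answers a question of Schoen in genus zero. We also determine exactly which asymptotic necksizes a constant mean curvature surface of genus zero can have. Neither result assumes any symmetry.
\end{abstract}

\section{Introduction}

By the work of Meeks \cite{Mee88} and Korevaar, Kusner and Solomon \cite{KKS89}, every end of a properly embedded surface in $\R^3$ with finite topology and nonzero constant mean curvature (CMC) converges to a Delaunay unduloid. When the mean curvature is $1$, an unduloid is determined up to rigid motions by its necksize $n\in(0,\pi]$, and $n=\pi$ is the round cylinder. The total curvature $\int\abs{K}$ of the surface is finite exactly when all of its ends are cylindrical. Schoen asked whether the sphere and the cylinder are the only complete embedded, or Alexandrov embedded, CMC surfaces of finite total curvature. The question is recorded by Gro{\ss}e-Brauckmann, Kusner and Sullivan \cite{GKS98}, who proposed Alexandrov embedded counterexamples of genus one on the evidence of computer experiments. In genus zero they later obtained a positive answer for surfaces with three ends \cite{GKS03} and, more generally, for coplanar surfaces \cite{GKS07}. Their proofs start from a mirror plane supplied by Alexandrov reflection. With $k\geq4$ ends there need not be such a plane: the coplanar surfaces form a family of dimension $2k-3$ in a moduli space of virtual dimension $3k-6$ \cite{KMP96}.

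In this article we settle the genus zero case in full. Theorem~\ref{thm schoen} states that \emph{an Alexandrov embedded CMC surface of genus zero and finite total curvature is a round sphere or a round cylinder}. This is a CMC counterpart of the theorem of L\'opez and Ros \cite{LR91} on the plane and the catenoid. We deduce it from Theorem~\ref{thm central}, which holds in every genus and characterises the cylinder by the holonomy of a flat connection. We do not answer Schoen's question in positive genus.

Kusner \cite[Section 4]{Kus05} asked which necksizes can occur, and how they depend on the conformal type. Theorem~\ref{thm necksizes} answers the first question in genus zero: \emph{for $k\geq3$, a vector $(n_1,\dots,n_k)\in(0,\pi]^k$ occurs if and only if it differs from $(\pi,\dots,\pi)$ and satisfies}
\begin{equation}\label{eq biswas}
\sum_{i\in I}n_i-\sum_{i\notin I}n_i\leq(\abs{I}-1)\pi
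\quad\text{for every } I\subset\{1,\dots,k\}\text{ with }\abs{I}\text{ odd}.
\end{equation}
In particular, at most $k-2$ ends are cylindrical. The inequalities \eqref{eq biswas} are those of Biswas \cite{Bis98}, and their relevance to CMC surfaces is known \cite{Kus05,KSS04,GKS07}. For even $k$ they are satisfied by $(\pi,\dots,\pi)$, and this vector is a limit of vectors that do occur. The new point is that it does not occur itself.

The proof plays two inequalities against each other. A loop on the surface whose lift to the conjugate cousin in $S^3$ joins antipodal points has length at least $\pi$. A stable free boundary minimal disc in the solid bounded by the surface has boundary length at most $\pi$, with equality only for the cylinder. In genus zero, if all ends are cylindrical, a surface of least area separating one end from the others has a component to which both inequalities apply. The difficulty is that a minimising sequence might escape to infinity, because the cross sections of a cylinder are degenerate critical points of area. We handle this in a way that resembles how Bera \cite{Ber25} treats asymptotically cylindrical associative submanifolds: the cross section is not held fixed but is allowed to move in its Morse--Bott family, and what remains of the equation is a finite dimensional obstruction map. Here this map is a function of one variable. In Section~\ref{sec cross sections} we show that it has a sign, which prevents the escape.

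Several ingredients come from earlier work. The conjugate cousin is due to Lawson \cite{Law70}, and we use the first order description in \cite{GKS03}. Combining stability with the Gauss--Bonnet theorem goes back to Schoen and Yau \cite{SY79}. The resulting length bound for free boundary surfaces appears in the work of Ambrozio \cite{Amb15}, who, following Bray, Brendle and Neves \cite{BBN10}, also uses a CMC foliation near a compact area minimiser. Our foliation lies near infinity, where no minimiser is available, and its mean curvature is controlled by the cousin instead. The existence half of Theorem~\ref{thm necksizes} rests on the classification in \cite{GKS07}.

\paragraph{Convention.} Surfaces are connected unless they are free boundary surfaces. A CMC surface is scaled so that its principal curvatures add up to $2$. The round cylinder then has radius $\frac12$ and circumference $\pi$. The length of a curve $\gamma$ is denoted by $\ell(\gamma)$.

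\section{Preliminaries}

This section collects the definitions and the known results that we need.

\subsection{$k$-unduloids}

\begin{definition}[\cite{GKS07}]\label{def unduloid}
Let $\overline W$ be a compact connected $3$-manifold whose boundary $\overline M$ is connected and of genus $g$, and let $q_1,\dots,q_k\in\overline M$ be distinct points. Set
\[
W:=\overline W\setminus\{q_1,\dots,q_k\},\qquad M:=\overline M\setminus\{q_1,\dots,q_k\}.
\]
Let $F:W\to\R^3$ be a proper immersion. Suppose that $f:=F|_M$ is a CMC immersion, that each of its ends is embedded, and that its mean curvature vector points into $W$. Then $M$ is said to be \textbf{Alexandrov embedded}, and is called a \textbf{$k$-unduloid} of genus $g$.
\end{definition}

We give $W$ the flat metric induced by $F$. Let $\mathbf n$ be the outward unit normal of $M=\partial W$ and put $\II(X,Y):=\inp{\nabla_X\mathbf n}{Y}$. Then $\operatorname{tr}\II=2$.

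\begin{example}\label{eg embedded}
A properly embedded CMC surface of finite topology is a $k$-unduloid, with $W$ the closed region on its mean convex side \cite{Mee88,KKS89}. The $0$-unduloids are the round spheres \cite{Ale62}. The $2$-unduloids are the \textbf{Delaunay unduloids}, that is, the noncompact embedded CMC surfaces of revolution \cite{KKS89}. The \textbf{necksize} $n\in(0,\pi]$ of a Delaunay unduloid is the length of its shortest parallel circles, which are called necks.
\end{example}

\begin{theorem}[Korevaar--Kusner--Solomon \cite{KKS89}]\label{thm KKS}
Each end of a $k$-unduloid is, outside a compact set, a normal graph over half of a Delaunay unduloid. The graphing function and all its derivatives decay exponentially.
\end{theorem}

\begin{definition}
The \textbf{necksize} $n_j$ of the $j$-th end is the necksize of this Delaunay unduloid. The end is \textbf{cylindrical} if $n_j=\pi$.
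\end{definition}

\begin{remark}\label{rmk total curvature}
If $n<\pi$, each period of the Delaunay unduloid contributes the same positive amount to $\int\abs K$. By Theorem~\ref{thm KKS}, a $k$-unduloid therefore has finite total curvature if and only if all its ends are cylindrical.
\end{remark}

Different ends may overlap in $\R^3$, but in $W$ each of them bounds its own solid tube.

\begin{lemma}\label{lem solid end}
Each $q_j$ has a punctured neighbourhood in $W$ which $F$ maps diffeomorphically onto the solid tube enclosed by the $j$-th end outside a large ball.
\end{lemma}

\begin{proof}
Let $B\subset W$ be a small closed half-ball around $q_j$, with $q_j$ removed, such that $E:=B\cap M$ is embedded. Choose $R$ so large that the frontier of $B$ is mapped into $\{\abs x<R\}$ and $f(E)$ divides $\{\abs x\geq R\}$ into two simply connected regions. Call the inside of the tube $O$ and the outside $O'$. Put $Z:=B\cap F^{-1}\{\abs x\geq R\}$. Since $F$ is a proper local diffeomorphism, $F|_Z$ is a trivial covering over each of $O$ and $O'$.

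The mean curvature vector points both into $W$ and into the tube. Hence a collar of $E\cap Z$ lies in one sheet over $O$. The union of that sheet with $E\cap Z$ is mapped diffeomorphically onto $\overline O$, and it is open and closed in $Z$. Every component of $Z$ contains a sheet and so is noncompact. As $B$ has only one end, there is no other component.
\end{proof}

\subsection{Free boundary surfaces}

\begin{definition}
A \textbf{free boundary surface} in $W$ is a compact, two-sided, smoothly embedded surface $\Sigma\subset W$ with $\partial\Sigma=\Sigma\cap M$ which meets $M$ orthogonally. We write $N$ for a unit normal, $A$ for the second fundamental form, and $h:=\dv_\Sigma N$. Along $\partial\Sigma$ the outward conormal of $\Sigma$ is $\mathbf n$, and $N$ is tangent to $M$. The surface is \textbf{minimal} if $h=0$. A minimal one is \textbf{stable} if the second variation of area
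\[
Q(u,u):=\int_\Sigma\big(\abs{\nabla u}^2-\abs A^2u^2\big)-\int_{\partial\Sigma}\II(N,N)u^2
\]
is non-negative for all $u\in C^\infty(\Sigma)$.
\end{definition}

\begin{lemma}\label{lem GB}
Every free boundary surface $\Sigma\subset W$ satisfies
\begin{equation}\label{eq GB}
\int_\Sigma\abs A^2+\int_{\partial\Sigma}\II(N,N)
=2\ell(\partial\Sigma)-2\pi\chi(\Sigma)+\frac12\int_\Sigma\big(\abs A^2+h^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $e$ be a unit tangent vector of $\partial\Sigma$. The geodesic curvature of $\partial\Sigma$ in $\Sigma$ is $\kappa=\inp{\nabla_e\mathbf n}{e}=\II(e,e)$. Since $\{e,N\}$ is an orthonormal frame of $TM$,
\begin{equation}\label{eq kappa}
\II(N,N)=2-\kappa.
\end{equation}
As $W$ is flat, $2K_\Sigma=h^2-\abs A^2$. Now use $\int_{\partial\Sigma}\kappa=2\pi\chi(\Sigma)-\int_\Sigma K_\Sigma$.
\end{proof}

For a measurable set $\Omega\subset W$ we denote by $\Per(\Omega)$ its perimeter in the interior of $W$, so that area on $M$ is not counted; see \cite{Mag12}. Sets which differ by a null set are identified. We use the following form of the regularity theory for minimisers. Regularity is a local matter and $W$ is locally a smooth domain in $\R^3$, so the Euclidean results apply.

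\begin{theorem}[\cite{GJ86,Gru87,DPM15}; see \cite{Mag12} for the interior]\label{thm regularity}
Suppose that $\Omega\subset W$ has finite perimeter and that $\Per(\Omega)\leq\Per(\Omega')$ whenever $\Omega\triangle\Omega'$ has compact closure in $W$. Let $\Sigma$ be the closure of the reduced boundary of $\Omega$ in the interior of $W$, and assume that $\Sigma$ is compact. Then $\Sigma$ is a free boundary minimal surface, it is the frontier of $\Omega$ in $W$, and each of its components is stable.
\end{theorem}

\section{Holonomy of $k$-unduloids}\label{sec holonomy}

In this section we attach a flat connection to a $k$-unduloid and bound the length of loops from below by its holonomy.

Identify $\R^3$ with the imaginary quaternions and $S^3$ with the unit quaternions. Orient $M$ so that $df(e_1)\times df(e_2)$ is the inward unit normal $\nu$ for every oriented orthonormal frame $e_1,e_2$. Let $J$ be the rotation with $Je_1=e_2$, and set
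\[
\alpha:=df\circ J\in\Omega^1(M,\R^3).
\]

\begin{prop}[{\cite{Law70}, \cite[Theorem 1.1]{GKS03}}]\label{prop flat}
The form $\alpha$ satisfies $d\alpha+\alpha\wedge\alpha=0$.
\end{prop}

\begin{proof}
We have $\alpha(e_1)=df(e_2)$ and $\alpha(e_2)=-df(e_1)$. Thus $d\alpha(e_1,e_2)=-\Delta f=-2\nu$, while
\[
(\alpha\wedge\alpha)(e_1,e_2)=2\,\alpha(e_1)\times\alpha(e_2)=2\nu.\qedhere
\]
\end{proof}

\begin{definition}\label{def holonomy}
For a piecewise smooth loop $\gamma:[0,1]\to M$, let $P:[0,1]\to S^3$ solve
\[
P'=P\,\alpha(\gamma'),\qquad P(0)=1.
\]
The \textbf{holonomy} of $\gamma$ is $\hol(\gamma):=P(1)$, and its \textbf{angle} is
\[
\vartheta(\gamma):=\dist_{S^3}\big(1,\hol(\gamma)\big)\in[0,\pi].
\]
\end{definition}

By Proposition~\ref{prop flat}, holonomy defines a homomorphism $\hol:\pi_1(M)\to S^3$. The angle is invariant under conjugation and inversion, so it depends only on the free homotopy class of the unoriented loop. Observe that $\vartheta(\gamma)=\pi$ if and only if $\hol(\gamma)=-1$.

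\begin{remark}
The solution of $d\tilde f=\tilde f\alpha$ on the universal cover of $M$ is the \textbf{conjugate cousin}, a minimal surface in $S^3$. The path $P$ is a left translate of the lift of $\gamma$ to the cousin. The cousin descends to a map $M\to\R P^3$ exactly when $\hol$ takes values in $\{\pm1\}$.
\end{remark}

\begin{prop}\label{prop length}
Let $M$ be a $k$-unduloid.
\begin{enumerate}[(i)]
\item Every loop $\gamma$ in $M$ satisfies $\ell(\gamma)\geq\vartheta(\gamma)$.
\item A loop which goes once around the $j$-th end has angle $n_j$.
\end{enumerate}
In particular, a loop which goes once around a cylindrical end has holonomy $-1$ and length at least $\pi$.
\end{prop}

\begin{proof}
Since $\abs{P'}=\abs{\alpha(\gamma')}=\abs{\gamma'}$, the path $P$ has length $\ell(\gamma)$. This proves (i).

Consider a neck of a Delaunay unduloid of necksize $n$, parametrised by arclength. Along it $\alpha(\gamma')$ is a constant unit vector $v$ parallel to the axis. Hence its holonomy is $\exp(nv)$, which has angle $n$ because $n\leq\pi$. By Theorem~\ref{thm KKS} there is a sequence of loops around the $j$-th end which, after translations, converge smoothly to such a neck with $n=n_j$, together with the normals along them. Their holonomies converge to $\exp(n_jv)$. The loops are freely homotopic and so have the same angle, which must be $n_j$.
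\end{proof}

\begin{cor}\label{cor polygon}
Let $M$ be a $k$-unduloid of genus zero. Then the image of $\hol$ is generated by elements $g_1,\dots,g_k\in S^3$ with
\[
g_1\cdots g_k=1\qquad\text{and}\qquad\dist_{S^3}(1,g_j)=n_j.
\]
\end{cor}

\begin{proof}
The fundamental group of a sphere with $k$ punctures is generated by loops around the punctures whose product is trivial.
\end{proof}

\section{Cross sections of cylindrical ends}\label{sec cross sections}

We now deform the cross sections of a cylindrical end and determine the sign of the resulting obstruction map. The genus of $M$ plays no role in this section.

Fix a cylindrical end and let $D\subset\R^2$ be the closed disc of radius $\frac12$. In cylindrical coordinates about its axis, the end is a graph $r=\frac12+v(\theta,t)$, where $v$ decays exponentially with all derivatives. By Lemma~\ref{lem solid end} and a radial stretch, we may identify the corresponding end of $W$ with $D\times[0,\infty)$, so that the metric converges in $C^\infty$ to the product metric $G_\infty$. For $\tau\geq1$, let $G_\tau$ be the metric on $D\times[-1,1]$ obtained by translating $D\times[\tau-1,\tau+1]$. Then
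\begin{equation}\label{eq metrics}
G_\tau\to G_\infty\quad\text{and}\quad\partial_\tau G_\tau\to0\quad\text{in }C^\infty\text{ as }\tau\to\infty.
\end{equation}

For $G_\infty$, each $D\times\{t\}$ is a free boundary minimal disc. Its deformation operator is the Neumann Laplacian, whose kernel and cokernel consist of the constants. The kernel is integrated by the translations, so the cross section is Morse--Bott. We therefore let its position $\tau$ vary and solve the equation modulo the cokernel.

\begin{prop}\label{prop foliation}
There are $\tau_0>0$, a smooth function $\ob:[\tau_0,\infty)\to\R$ and a smooth family of free boundary discs $D_\tau\subset W$, $\tau\geq\tau_0$, with the following properties.
\begin{enumerate}[(i)]
\item The discs $D_\tau$ foliate a neighbourhood of infinity in $D\times[0,\infty)$, and each $\partial D_\tau$ goes once around the end.
\item With respect to the unit normal $N$ pointing towards infinity, $D_\tau$ has constant mean curvature $h=\ob(\tau)$.
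\item $\ob(\tau)\to0$ as $\tau\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\beta\in(0,1)$ and let $C^{2,\beta}_0(D)$ be the space of $C^{2,\beta}$ functions with mean zero. For a metric $G$ on $D\times[-1,1]$ which is $C^5$-close to $G_\infty$, a small $w\in C_0^{2,\beta}(D)$ and $c\in\R$, define
\[
\mathcal F(G,w,c):=\big(h_{G,w}-c,\ \inp{N_{G,w}}{\mathbf n_G}_G\big)\in C^{0,\beta}(D)\times C^{1,\beta}(\partial D).
\]
Here $N_{G,w}$ and $h_{G,w}$ are the upward unit normal and the mean curvature of the graph of $w$, and $\mathbf n_G$ is the outward unit normal of $\partial D\times[-1,1]$. The map $\mathcal F$ is continuously differentiable and $\mathcal F(G_\infty,0,0)=0$. Its linearization in $(w,c)$ at this point is
\[
(w,c)\mapsto(-\Delta w-c,\ -\partial_rw).
\]
This is an isomorphism: for given data there is exactly one $c$ for which the Neumann problem is solvable, and the solution with mean zero is unique.

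By the implicit function theorem there is a $C^1$ map $G\mapsto(w(G),c(G))$, defined near $G_\infty$ and vanishing there, with $\mathcal F(G,w(G),c(G))=0$. For large $\tau$ put $w_\tau:=w(G_\tau)$ and $\ob(\tau):=c(G_\tau)$, and let $D_\tau$ be the graph of $\tau+w_\tau$. By Schauder theory $w_\tau$ is smooth, and by the implicit function theorem in $C^{m,\beta}$, $m\geq2$, it depends smoothly on $\tau$. By \eqref{eq metrics}, both $w_\tau$ and $\partial_\tau w_\tau$ tend to zero in $C^{2,\beta}$, and $\ob(\tau)\to0$. In particular $\partial_\tau(\tau+w_\tau)>0$ for large $\tau$, which gives (i).
\end{proof}

We call $\ob$ the \textbf{obstruction map} of the end. Its zeros are the leaves which are minimal.

\begin{prop}\label{prop sign}
The obstruction map is non-increasing and non-negative.
\end{prop}

\begin{proof}
Regard $\tau$ as a function on the foliated region and let $u:=1/\abs{\nabla\tau}>0$. The vector field $uN$ is tangent to $M$ along $M$, and its flow carries leaves to leaves. Differentiating the mean curvature and the relation $\inp N{\mathbf n}=0$ along this flow gives
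\[
\ob'(\tau)=-\Delta u-\abs A^2u\quad\text{on }D_\tau,\qquad
\partial_{\mathbf n}u=\II(N,N)\,u\quad\text{on }\partial D_\tau.
\]
Divide the first equation by $u$ and integrate by parts:
\[
\ob'(\tau)\int_{D_\tau}\frac1u
=-\int_{D_\tau}\abs{\nabla\log u}^2-\int_{D_\tau}\abs A^2-\int_{\partial D_\tau}\II(N,N).
\]
By Lemma~\ref{lem GB} with $\chi(D_\tau)=1$, this becomes
\begin{equation}\label{eq monotone}
\ob'(\tau)\int_{D_\tau}\frac1u
=-2\big(\ell(\partial D_\tau)-\pi\big)-\int_{D_\tau}\Big(\abs{\nabla\log u}^2+\tfrac12\abs A^2+\tfrac12\ob(\tau)^2\Big).
\end{equation}
The loop $\partial D_\tau$ goes once around a cylindrical end, so $\ell(\partial D_\tau)\geq\pi$ by Proposition~\ref{prop length}. Hence $\ob'\leq0$. Since $\ob(\tau)\to0$ as $\tau\to\infty$, it follows that $\ob\geq0$.
\end{proof}

For $T>\tau_0$ set $U(T):=\bigcup_{\tau>T}D_\tau$. The next result says that area cannot be saved by moving into the end.

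\begin{cor}\label{cor truncation}
Let $\Omega\subset W$ have finite perimeter and let $U=U(T)$.
\begin{enumerate}[(i)]
\item If $\Omega\cap U$ is bounded, then $\Per(\Omega\setminus U)\leq\Per(\Omega)$.
\item If $U\setminus\Omega$ is bounded, then $\Per(\Omega\cup U)\leq\Per(\Omega)$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (ii) is part (i) for the complement of $\Omega$. To prove (i), let $a^+$ and $a^-$ be the traces on $D_T$ of the characteristic function of $\Omega$, taken from $U$ and from the other side respectively. Write $\Per(\Omega;U)$ for the part of the perimeter which lies in $U$. The unit vector field $N$ on $\overline U$ is tangent to $M$ along $M$, and $\dv N=\ob\circ\tau\geq0$. The divergence theorem on the bounded set $\Omega\cap U$ gives
\[
0\leq\int_{\Omega\cap U}\dv N\leq\Per(\Omega;U)-\int_{D_T}a^+.
\]
Therefore
\[
\Per(\Omega)-\Per(\Omega\setminus U)
=\Per(\Omega;U)+\int_{D_T}\big(\abs{a^+-a^-}-a^-\big)
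\geq\int_{D_T}\big(a^++\abs{a^+-a^-}-a^-\big)\geq0.\qedhere
\]
\end{proof}

\section{$k$-unduloids with cylindrical ends}\label{sec main}

In this section we prove Theorem~\ref{thm central} and Theorem~\ref{thm schoen}. We first construct a surface of least area which cuts off one end, and then bound the boundary length of its components from above.

\begin{prop}\label{prop minimiser}
Let $M$ be a $k$-unduloid, $k\geq1$, all of whose ends are cylindrical. Then there is a free boundary minimal surface $\Sigma\subset W$ with stable components such that $\partial\Sigma$ is homologous in $H_1(M;\Z/2)$ to a loop going once around the first end.
\end{prop}

\begin{proof}
Apply Section~\ref{sec cross sections} to every end. We obtain leaves $D_{j,\tau}$ and regions $U_j(T)$, $j=1,\dots,k$, for all $T\geq T_0$ and some $T_0$. For each $T$ these regions are disjoint, and their complement in $W$ is compact by Lemma~\ref{lem solid end}. Let $\mathcal A_T$ be the class of sets $\Omega\subset W$ of finite perimeter with
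\[
U_1(T)\subset\Omega\qquad\text{and}\qquad\Omega\cap U_j(T)=\emptyset\quad\text{for }j\geq2,
\]
and put $\mathcal A:=\bigcup_{T\geq T_0}\mathcal A_T$.

The class $\mathcal A_{T_0}$ contains $U_1(T_0)$, and its members agree outside a compact set. By compactness and lower semicontinuity, it contains a set $\Omega$ of least perimeter. If $\Omega'\in\mathcal A$, then
\[
\big(\Omega'\cup U_1(T_0)\big)\setminus\bigcup_{j\geq2}U_j(T_0)
\]
belongs to $\mathcal A_{T_0}$, and by Corollary~\ref{cor truncation} its perimeter is at most $\Per(\Omega')$. Hence $\Omega$ has least perimeter in all of $\mathcal A$.

The class $\mathcal A$ is preserved by modifications on compact sets which keep the perimeter finite. Theorem~\ref{thm regularity} therefore shows that the frontier $\Sigma$ of $\Omega$ is a free boundary minimal surface with stable components. For $T>T_0$, the set $(\overline\Omega\cap M)\setminus U_1(T)$ is a compact subsurface of $M$ with boundary $\partial\Sigma\cup\partial D_{1,T}$. This proves the last assertion.
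\end{proof}

The inequality in the next proposition is a case of the one in \cite{Amb15}.

\begin{prop}\label{prop stable}
Let $M$ be a $k$-unduloid and let $\Sigma\subset W$ be a connected stable free boundary minimal surface. Then $\Sigma$ is a disc and $\ell(\partial\Sigma)\leq\pi$. If equality holds, then $M$ is the round cylinder.
\end{prop}

\begin{proof}
There is no closed immersed minimal surface in $\R^3$, so $\partial\Sigma\neq\emptyset$. By Lemma~\ref{lem GB},
\[
0\leq Q(1,1)=2\pi\chi(\Sigma)-2\ell(\partial\Sigma)-\frac12\int_\Sigma\abs A^2.
\]
Thus $\chi(\Sigma)>0$. It follows that $\Sigma$ is a disc and $\ell(\partial\Sigma)\leq\pi$.

Suppose that $\ell(\partial\Sigma)=\pi$. Then $A=0$ and $Q(1,1)=0$. Since $Q$ is non-negative,
\[
0=Q(1,u)=-\int_{\partial\Sigma}\II(N,N)\,u\qquad\text{for all }u\in C^\infty(\Sigma).
\]
Hence $\II(N,N)=0$ on $\partial\Sigma$, and $\kappa=2$ by \eqref{eq kappa}. So $F(\Sigma)$ lies in a plane, $f$ maps $\partial\Sigma$ once around a circle of radius $\frac12$ in that plane, and $\mathbf n$ is the outward radial vector along this circle.

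Let $C$ be the round cylinder which meets the plane orthogonally in this circle. Near $\partial\Sigma$ the surface $M$ is a normal graph over $C$ of a function which vanishes to first order along the circle. Both this function and the zero function solve the CMC equation. The equation is elliptic and real analytic, so its solutions are real analytic and their Cauchy data along the circle determine all their derivatives there. The graphing function therefore vanishes. Since $M$ is connected and real analytic, $f(M)\subset C$.

Now $f:M\to C$ is a local isometry from a complete surface and hence a covering. It maps the loop $\partial\Sigma$ to a generator of $\pi_1(C)$, so it is a diffeomorphism.
\end{proof}

We can now characterise the cylinder among $k$-unduloids of arbitrary genus.

\begin{theorem}\label{thm central}
Let $M$ be a $k$-unduloid of any genus with $k\geq1$. If its holonomy takes values in $\{\pm1\}$, then $M$ is the round cylinder.
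\end{theorem}

\begin{proof}
By Proposition~\ref{prop length}(ii), every necksize is $0$ or $\pi$. Necksizes are positive, so all ends are cylindrical and each has holonomy $-1$. The holonomy factors through a homomorphism
\[
H_1(M;\Z/2)\to\{\pm1\}.
\]
Let $\Sigma$ be the surface in Proposition~\ref{prop minimiser}. This homomorphism takes the value $-1$ on $[\partial\Sigma]$. By Proposition~\ref{prop stable} the components of $\Sigma$ are discs, so one of them, say $\Sigma_0$, has $\hol(\partial\Sigma_0)=-1$. Proposition~\ref{prop length}(i) gives $\ell(\partial\Sigma_0)\geq\pi$. Thus $\Sigma_0$ realises equality in Proposition~\ref{prop stable}, and $M$ is the round cylinder.
\end{proof}

\begin{theorem}\label{thm schoen}
Let $M$ be a CMC surface of genus zero in $\R^3$ which is properly embedded, or Alexandrov embedded. If $\int_M\abs K<\infty$, then $M$ is a round sphere or a round cylinder.
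\end{theorem}

\begin{proof}
By Huber's theorem \cite{Hub57}, a complete surface of finite total curvature has finite topology. In either case $M$ is therefore a $k$-unduloid; see Example~\ref{eg embedded}. If $k=0$, it is a round sphere \cite{Ale62}. If $k\geq1$, all its ends are cylindrical by Remark~\ref{rmk total curvature}. The generators in Corollary~\ref{cor polygon} are then all equal to $-1$, and Theorem~\ref{thm central} applies.
\end{proof}

\begin{remark}
We comment on the hypotheses of Theorem~\ref{thm schoen}.
\begin{enumerate}[(i)]
\item For embedded surfaces, properness may be replaced by completeness. Indeed, Meeks and Tinaglia \cite{MT19} proved that complete embedded CMC surfaces of finite topology are proper.
\item The statement fails for immersed surfaces. The bubbletons of Sterling and Wente \cite{SW93} have genus zero and two ends asymptotic to a round cylinder.
\item The genus enters only through Corollary~\ref{cor polygon}. In positive genus, Theorem~\ref{thm central} shows that the conjugate cousin of a noncompact example of finite total curvature never closes up in $\R P^3$.
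\end{enumerate}
\end{remark}

\section{Necksizes of $k$-unduloids of genus zero}\label{sec necksizes}

In this section we determine the image of the moduli space of genus zero $k$-unduloids under the necksize map. We begin with two elementary lemmas on polygons.

\begin{definition}
A vector $n\in[0,\pi]^k$ is \textbf{admissible} if it satisfies \eqref{eq biswas}. A \textbf{polygon} in $S^3$ with side lengths $n$ is a cyclic sequence of points $p_1,\dots,p_k\in S^3$ with $\dist(p_{i-1},p_i)=n_i$.
\end{definition}

The first lemma is known \cite{Bis98}, and we include a proof for completeness.

\begin{lemma}\label{lem biswas}
Let $k\geq3$. There is a polygon in $S^3$ with side lengths $n\in[0,\pi]^k$ if and only if $n$ is admissible.
\end{lemma}

\begin{proof}
Call a vertex of a cube $[0,\pi]^m$ even or odd according to the number of its coordinates which equal $\pi$. For $a\in[0,\pi]^m$ let $e(a)$ and $o(a)$ be the $\ell^1$-distances from $a$ to the set of even vertices and to the set of odd vertices. Then $e(a)+o(a)\geq\pi$, and $n$ is admissible if and only if $o(n)\geq\pi$.

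Given a polygon, put $g_i:=p_{i-1}^{-1}p_i$, so that $g_1\cdots g_k=1$. Let $\abs I$ be odd and replace $g_i$ by $-g_i$ for $i\in I$. The product becomes $-1$, and the triangle inequality gives
\[
\pi\leq\sum_{i\in I}(\pi-n_i)+\sum_{i\notin I}n_i.
\]
This is \eqref{eq biswas}.

We prove the converse by induction on $k$. For $k=3$, admissibility consists of the triangle inequalities and $n_1+n_2+n_3\leq2\pi$, which are the conditions for a spherical triangle to exist. For $k\geq4$ write $n=(a,b)$ with $a=(n_1,n_2)$. Admissibility of $n$ means that
\[
o(a)+e(b)\geq\pi\qquad\text{and}\qquad e(a)+o(b)\geq\pi.
\]
For $x\in[0,\pi]$, the vector $(a,x)$ is admissible if and only if $\pi-o(a)\leq x\leq e(a)$, and likewise for $(x,b)$. The three intervals
\[
[\pi-o(a),e(a)],\qquad[\pi-o(b),e(b)],\qquad[0,\pi]
\]
are nonempty and meet pairwise, so they have a common point $x$. By induction there are polygons with side lengths $(a,x)$ and $(x,b)$. Move one of them by an isometry of $S^3$ so that the two sides of length $x$ coincide, and remove that side.
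\end{proof}

\begin{definition}[{\cite[Section 2.1]{GKS07}}]
A \textbf{spherical $k$-gon} is a metric on the open disc, locally isometric to $S^2$, whose completion boundary is a circle made up of $k$ vertices and $k$ edges, each edge developing to a great circle arc of length at most $\pi$. The angles at the vertices may be arbitrarily large.
\end{definition}

\begin{theorem}[{\cite[Main Theorem and Section 2.1]{GKS07}}]\label{thm GKS}
Let $k\geq3$. For every spherical $k$-gon there is a coplanar $k$-unduloid of genus zero whose necksizes are the edge lengths of the $k$-gon.
\end{theorem}

\begin{lemma}\label{lem kgon}
Let $p_1,\dots,p_k$ be a polygon in $S^3$ with positive side lengths and at least three distinct vertices. Then there is a spherical $k$-gon with the same side lengths.
\end{lemma}

\begin{proof}
Let $k=3$. If the perimeter is $2\pi$, take a hemisphere with three marked points on its boundary. If the perimeter is less than $2\pi$ and the triangle inequalities are strict, take a convex spherical triangle. In the remaining case one side length is the sum of the other two and is less than $\pi$. Then slit $S^2$ along an arc of that length and mark the third vertex on one side of the slit.

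Let $k\geq4$. We claim that there is an index $i$ such that $p_{i-1}\neq p_{i+1}$ and the points other than $p_i$ still take three distinct values. There is an index $j$ with $p_{j-1}\neq p_{j+1}$, since otherwise the polygon would have only two distinct vertices. If $i=j$ does not work, then the value $p_j$ occurs only once. In that case $i=j+1$ works, because $p_j,p_{j+2},p_{j+3}$ are distinct. This proves the claim.

By induction there are a spherical $3$-gon for $p_{i-1},p_i,p_{i+1}$ and a spherical $(k-1)$-gon for the polygon with $p_i$ removed. Glue them along their edges of length $\dist(p_{i-1},p_{i+1})>0$.
\end{proof}

\begin{theorem}\label{thm necksizes}
Let $k\geq3$ and $n=(n_1,\dots,n_k)\in(0,\pi]^k$. The following are equivalent.
\begin{enumerate}[(i)]
\item There is a $k$-unduloid of genus zero with necksizes $n$.
\item There is a coplanar $k$-unduloid of genus zero with necksizes $n$.
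\item The vector $n$ satisfies \eqref{eq biswas} and $n\neq(\pi,\dots,\pi)$.
\end{enumerate}
In particular, a $k$-unduloid of genus zero has at most $k-2$ cylindrical ends.
\end{theorem}

\begin{proof}
Clearly (ii) implies (i). Assume (i). With the notation of Corollary~\ref{cor polygon}, the points $p_j:=g_1\cdots g_j$ form a polygon in $S^3$ with side lengths $n$. Hence $n$ is admissible by Lemma~\ref{lem biswas}. Since $k\geq3$, Theorem~\ref{thm schoen} and Remark~\ref{rmk total curvature} exclude $n=(\pi,\dots,\pi)$. This proves (iii).

Assume (iii), and choose a polygon in $S^3$ with side lengths $n$. Suppose that it has only two distinct vertices. Then they alternate, $k$ is even, and $n=(a,\dots,a)$ with $0<a<\pi$. Replace $p_1$ by a different point at distance $a$ from $p_2=p_k$. This keeps the side lengths and produces three distinct vertices. In all cases, Lemma~\ref{lem kgon} and Theorem~\ref{thm GKS} now give (ii).

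Finally, suppose that $k-1$ ends are cylindrical. Then $k-1$ of the $g_j$ equal $-1$, so the last one is $\pm1$. Its necksize is positive and hence equals $\pi$, which contradicts (iii).
\end{proof}

The bound $k-2$ is attained for every $k\geq3$ \cite{GKS07}. For even $k$ we also learn something about the dependence on the conformal type. Let $\mathcal R_{0,k}$ be the moduli space of Riemann spheres with $k$ labelled punctures.

\begin{cor}\label{cor conformal}
Let $k\geq4$ be even. For every compact set $\mathcal K\subset\mathcal R_{0,k}$ there is $\delta>0$ such that every $k$-unduloid of genus zero with conformal type in $\mathcal K$ satisfies
\[
n_1+\dots+n_k\leq k\pi-\delta.
\]
No such $\delta$ works for all conformal types at once.
\end{cor}

\begin{proof}
Kusner \cite[Theorem 2.1]{Kus05} proved that the map which sends a $k$-unduloid of genus zero, taken modulo rigid motions, to its conformal type and necksizes is continuous and proper into $\mathcal R_{0,k}\times(0,\pi]^k$. Its image is therefore closed. By Theorem~\ref{thm necksizes} the image misses the compact set $\mathcal K\times\{(\pi,\dots,\pi)\}$, and the first assertion follows.

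For even $k$ and $0<a<\pi$, the vector $(a,\dots,a)$ gives the side lengths of an alternating polygon and so is admissible. By Theorem~\ref{thm necksizes} it occurs, which proves the second assertion.
\end{proof}

\begin{remark}
Corollary~\ref{cor conformal} shows that, for even $k\geq4$, no single conformal type realises all the necksizes in Theorem~\ref{thm necksizes}. We do not determine the necksizes which occur on a given conformal type, so that part of Kusner's problem remains open.
\end{remark}

\end{document}
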